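\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Canonical models and volume comparison\\ for Type III Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an almost monotone entropy for collapsing Ricci flows with curvature $O(1/t)$ on closed manifolds of any dimension. With it we show that such a flow has a Kodaira dimension $\kappa$: every sequence of times has a blow-down limit of the maximal dimension $\kappa$, and every such limit is an orbifold of finite volume whose local covers are expanding solitons. No diameter bound is assumed. We also prove that the diameter is at most $C\sqrt t\,(\log t)^C$, and that the volume growth has a sharp gap.
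\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the large-time geometry of Ricci flows that collapse. The usual monotone quantities see the volume of the manifold, which after rescaling tends to zero. We introduce an entropy that sees the volume of the collapsed limit instead.

The model for our results is the K\"ahler-Ricci flow on a manifold with semi-ample canonical bundle. Song and Tian \cite{ST} constructed a generalized K\"ahler-Einstein metric on the canonical model, whose dimension is the Kodaira dimension. Tian and Zhang \cite{TZ} proved a relative volume comparison along Ricci flow, and deduced Gromov-Hausdorff convergence to this metric for elliptic surfaces. Their conjectures on the local Ricci bound and on convergence in general are now theorems of Hein-Lee-Tosatti \cite{HLT} and Lee-Tosatti-Zhang \cite{LTZ}. We ask how much of this picture holds without a complex structure.

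Let $g(t)$, $t\ge\frac12$, be a Ricci flow on a closed connected $n$-manifold $M$. It is of \emph{Type III} if
\begin{equation}\label{III}
|Rm|\le K/t.
\end{equation}
The basic result on such flows is the following.

\begin{theorem}[Lott \cite{Lo10}]
Let $n=3$ and let $M$ be orientable. If $g(t)$ is of Type III and $\diam(M,g(t))=O(\sqrt t)$, then $M$ is geometric, and the rescaled flows on the universal cover converge to a homogeneous expanding soliton.
\end{theorem}

Bamler \cite{Ba} proved that (\ref{III}) is automatic in dimension three. The diameter hypothesis is not automatic, since it fails on non-geometric manifolds. Lott \cite{Lo26} recently verified it for the flat, Nil and Sol geometries. In higher dimensions the collapsed fibres may be arbitrary nilmanifolds. Soliton limits were found for homogeneous flows by B\"ohm-Lafuente \cite{BL1}, and for certain flows with nilpotent symmetry by Gindi-Streets \cite{GS} and Gindi \cite{Gi}.

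A \emph{blow-down limit} is a pointed Gromov-Hausdorff limit $X$ of $(M,t_k^{-1}g(t_k),x_k)$ with $t_k\to\infty$. Locally, $X$ is the quotient of a smooth limit of local covers by a local group of isometries. Let $\kappa\in\{0,\dots,n\}$ be the largest dimension of a blow-down limit. Our main result shows that $\kappa$ plays the part of the Kodaira dimension.

\begin{theorem}\label{model}
Let $g(t)$ be a Type III Ricci flow on a closed manifold.
\begin{enumerate}
\item For every sequence $t_k\to\infty$ there are points $x_k$ such that a subsequence of $(M,t_k^{-1}g(t_k),x_k)$ has a limit of dimension $\kappa$.
\item Every blow-down limit of dimension $\kappa$ is a complete Riemannian orbifold of finite volume. Its local covers are expanding Ricci solitons: locally $\Ric+\frac12g+\frac12\mathcal L_Yg=0$ for some vector field $Y$.
\end{enumerate}
\end{theorem}

\begin{remark}
These finite volume limits are what we call canonical models. They can be noncompact, as the cusped hyperbolic pieces of a $3$-manifold show. We do not prove that they are independent of the sequence.
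\end{remark}

The same entropy gives a volume comparison between different times. Put
\[
\mathcal V(t)=\int_M\frac{dv_{g(t)}(x)}{\vol_{g(t)}B_{g(t)}(x,\sqrt t)}.
\]
By Bishop-Gromov, $\mathcal V(t)$ is comparable to the number of balls of radius $\sqrt t$ needed to cover $M$.

\begin{theorem}\label{comparison}
There is $C=C(n,K)$ such that, under {\rm(\ref{III})},
\[
\mathcal V(t_2)\le C\big(1+\log(t_2/t_1)\big)^C\,\mathcal V(t_1),\qquad 1\le t_1\le t_2.
\]
\end{theorem}

\begin{corollary}\label{diameter}
Under {\rm(\ref{III})}, $\diam(M,g(t))\le C\,\mathcal V(1)\sqrt t\,(1+\log t)^C$ for $t\ge1$.
\end{corollary}

Direct integration of (\ref{III}) gives only a power of $t$ depending on $K$. By the results quoted above, the logarithmic factor cannot be omitted. Finally, once the volume has collapsed, it loses a whole dimension.

\begin{theorem}\label{gap}
There are $\varepsilon_0,C>0$, depending only on $n$ and $K$, with the following property. If {\rm(\ref{III})} holds and $\vol(M,g(t_1))\le\varepsilon_0t_1^{n/2}$ for some $t_1\ge1$, then
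\[
\vol(M,g(t))\le C\,(t/t_1)^{(n-1)/2}\vol(M,g(t_1)),\qquad t\ge t_1.
\]
\end{theorem}

The product of a circle and a closed hyperbolic manifold shows that the exponent is sharp.

Our entropy is the expander entropy of Feldman-Ilmanen-Ni \cite{FIN} with a weight. Weighting by the fibre volume is Lott's idea for torus bundles \cite{Lo10}; see \cite{NT} for the related Bochner formula. Correcting the volume of a nilpotent fibre by Lauret's stratification \cite{La} is an idea of B\"ohm-Lafuente \cite{BL1,BL2}. These works use an exact symmetry with orbits of a fixed type. Here the weight is built on $M$ itself, where the symmetry is approximate and the dimension and type of the fibres vary from point to point. It is essential that the errors can be made summable in time.

Section 2 extracts approximate Killing fields from short loops, and Section 3 constructs the correction for nilpotent fibres. Section 4 proves the entropy inequality. Theorems \ref{comparison} and \ref{gap} are proved in Section 5, and Theorem \ref{model} in Section 6. Section 7 discusses what remains open.

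\section{Short loops and approximate Killing fields}

Put $s=\log t$ and replace $g(t)$ by $g(t)/t$. Then
\begin{equation}\label{flow}
\partial_sg=-2\Ric-g,
\end{equation}
and by Shi's estimates all derivatives of the curvature are bounded for $s\ge-\frac12$. Write $\Box=\partial_s-\Delta$. Until Section 6, the constants $C,c>0$ depend only on $n$ and $K$.

\subsection{Basic estimates}

Fix $(x,s)$ with $s\ge0$, and pull the flow back by the exponential map of $g(s)$ at $x$. For a small $r_0$ this gives a smooth flow with uniform bounds on a neighbourhood of $Q=\{|y|\le r_0,\ |s'-s|\le r_0\}$. Each short geodesic loop at $x$ defines a local deck transformation $\gamma$, which is an isometry at all times. We call $\gamma$ a \emph{loop}.

Let $E=TM\oplus\mathfrak{so}(TM)$, a bundle of rank $N=n(n+1)/2$. The jet of a vector field $\xi$ is $J\xi=(\xi,-(\nabla\xi)^{\rm skew})\in E$. For Killing fields, $J[\xi,\eta]=B(J\xi,J\eta)$, where, with a suitable sign convention for $R$,
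\begin{equation}\label{Kostant}
B\big((v,A),(v',A')\big)=\big(Av'-A'v,\ [A,A']+R(v,v')\big);
\end{equation}
see \cite{Ko}. The equations for the jet of a Killing field also show that $\|\xi\|\le C(|J\xi(0)|+\|\mathcal L_\xi g\|)$ in the $C^k$ norms.

For a loop close to the identity put $\xi_\gamma(y)=\gamma(y)-y$ and
\[
\hat\gamma(y,s')=\big(\exp_y^{-1}\gamma(y),\,-\log(P^{-1}d\gamma_y)\big)\in E_y,\qquad|\gamma|=|\hat\gamma(0,s)|,
\]
where $P$ is parallel transport from $y$ to $\gamma(y)$. The second derivatives of an isometry are determined by its $1$-jet. So Gronwall's inequality and Taylor expansion give the following familiar estimates in every $C^k(Q)$, for $|\gamma|,|\eta|\le\rho_*$ small (compare \cite{BK}):
\begin{equation}\label{loops}
\begin{gathered}
\|\xi_\gamma\|\le C|\gamma|,\qquad\|\mathcal L_{\xi_\gamma}g\|+\|\hat\gamma-J\xi_\gamma\|\le C|\gamma|^2,\\
\|\widehat{\gamma\eta}-\hat\gamma-\hat\eta\|\le C|\gamma||\eta|,\qquad
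\|\xi_{[\gamma,\eta]}-[\xi_\gamma,\xi_\eta]\|\le C|\gamma||\eta|(|\gamma|+|\eta|).
\end{gathered}
\end{equation}
Here the group commutator is ordered so that the sign is correct.

Let $\#(\rho)$ be the number of loops with $|\gamma|\le\rho$, including the identity. Left multiplication is almost a translation. Hence for $\rho\le\rho'\le\rho_*$ the ratio $\#(\rho')/\#(\rho)$ is comparable to the $\rho$-packing number of $\{\hat\gamma(0,s):|\gamma|\le\rho'\}$. In particular $\#$ is doubling.

Fix a nonincreasing cutoff $\chi$, equal to $1$ on $[0,1]$ and $0$ on $[4,\infty)$, and put
\[
\Theta_\rho=\sum_\gamma\chi(|\hat\gamma|^2/\rho^2).
\]
This is a smooth function on space-time, comparable to $\#(\rho)$. All derivatives of $\log\Theta_\rho$ in space, time and $\log\rho$ are bounded. The multiplicity of the exponential map is comparable to $\#(\rho_*)$, so
\begin{equation}\label{count}
c\rho^N\le\Theta_\rho(x)\vol B(x,1)\le C.
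\end{equation}

Finally, suppose that $\alpha\ge0$ has average at most $\eta$ on every lifted ball of a fixed small radius, and that $\log U$ is Lipschitz. Since the geodesic flow preserves the Liouville measure,
\begin{equation}\label{average}
\int_M\alpha U\le C\eta\int_MU,
\end{equation}
where $C$ also depends on the Lipschitz constant.

\subsection{Selection of a scale}

Let $L$ be a large parameter. Put $N'=2N+4$ and
\[
\rho_j=e^{-(N'-j)L},\qquad\tau=\rho_{-1},\qquad\Lambda=\rho_{N+1},
\]
so that $\Lambda^2=e^{-L}\tau$. For $0\le j\le N$ define
\[
h_j=\tfrac12j^2L-\log\Theta_{\rho_j},\qquad U_j=\{h_j<\min_ih_i+L/8\}.
\]
The numbers $c_j=jN'-j^2/2$ satisfy $c_{j+1}-c_j\ge1$, and
\begin{equation}\label{offset}
h_j-c_jL=-\log(\rho_j^{-j}\Theta_{\rho_j}).
\end{equation}

At $(x,s)$ choose loops inductively. Let $V_i\subset E_x$ be the span of $\hat\gamma_1,\dots,\hat\gamma_i$. Let $\gamma_{i+1}$ be a smallest loop with $|\gamma|\le\Lambda$ and $\dist(\hat\gamma,V_i)\ge\tau$, and put $\ell_{i+1}=|\gamma_{i+1}|$. Once no such loop exists, set the remaining $\ell_i$ equal to $\Lambda$. Put $\ell_0=\tau$.

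\begin{lemma}\label{scale}
We have $\dist(\hat\gamma_{i+1},V_i)\ge c\ell_{i+1}$. If $(x,s)\in U_j$, then
\[
\ell_j\le e^{-\theta L}\rho_j,\qquad\ell_{j+1}\ge e^{\theta L}\rho_j,\qquad\theta=1/(4N+4).
\]
\end{lemma}

\begin{proof}
By (\ref{loops}), if $\sum|m_a|\ell_a\le C\Lambda$, then the loop $\prod\gamma_a^{m_a}$ is within $C\Lambda^2\ll\tau$ of $\sum m_a\hat\gamma_a$.

We prove the first claim by induction. Write $\hat\gamma_{i+1}=v'+v''$ with $v'\in V_i$ and $v''\perp V_i$. Dirichlet's theorem gives integers $m_a$ and $2\le m\le C$ with $|mv'-\sum m_a\hat\gamma_a|\le\ell_{i+1}/4$. The loop $\gamma_{i+1}^m\prod\gamma_a^{-m_a}$ has distance at least $\tau$ from $V_i$, and its size is at most $\ell_{i+1}/2+C|v''|$. Minimality gives $|v''|\ge c\ell_{i+1}$.

Thus loops of size less than $\ell_{i+1}$ lie within $\tau$ of $V_i$, and they are $C\ell_i$-dense in the corresponding ball of $V_i$. Comparing packing numbers, we get
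\[
\log\Theta_\rho=\text{const}+\sum_{i=1}^N\log^+(\rho/\ell_i)+O(1),\qquad\tau\le\rho\le\Lambda.
\]
If $j\ge1$ and $\ell_j>e^{-\theta L}\rho_j$, this gives $h_j-h_{j-1}\ge(\frac12-N\theta)L-C>L/8$. If $j<N$ and $\ell_{j+1}<e^{\theta L}\rho_j$, it gives $h_j-h_{j+1}\ge(\frac12-(j+1)\theta)L-C>L/8$. Both contradict $(x,s)\in U_j$. The two remaining cases hold by the definition of $\ell_0$ and $\ell_{N+1}$.
\end{proof}

\subsection{The local model}

At a point of $U_j$ put $\xi_a=\xi_{\gamma_a}/\ell_a$ for $1\le a\le j$. These fields do not depend on time. Let
\[
G_{ab}=\langle\xi_a,\xi_b\rangle,\qquad\hat G_{ab}=\langle J\xi_a,J\xi_b\rangle.
\]
Then $G\le\hat G$, and $c\le\hat G\le C$ on $Q$.

\begin{lemma}\label{local}
There are $\theta_0=\theta_0(n)>0$ and a bounded nilpotent Lie bracket $\mu$ on $\mathbb R^j$ such that the following hold, where $\epsilon=e^{-\theta_0L}$ and the errors are measured in $C^{2N+2}(Q)$.
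\begin{enumerate}
\item[\rm(a)] $\mathcal L_{\xi_a}g=O(\epsilon)$ and $[\xi_a,\xi_b]=\sum\mu_{ab}^c\xi_c+O(\epsilon)$.
\item[\rm(b)] $|\xi_af|\le C\epsilon\|\nabla f\|_{C^{1/2}}$ for every function $f$ on $M$.
\item[\rm(c)] $h_j=\frac12\log\det\hat G+c_jL+{\rm const}+O(\epsilon)$.
\item[\rm(d)] The span of the $J\xi_a$ is $O(\epsilon)$-close to a smooth subbundle $\mathfrak n_j\subset E|_{U_j}$, defined independently of all choices.
\end{enumerate}
Statements {\rm(c)} and {\rm(d)} remain true, including derivatives in $L$, when $L$ varies by at most $1$ and the fields $\xi_a$ are kept fixed.
\end{lemma}

\begin{proof}
Let $\rho=\rho_j$ and $\epsilon'=e^{-\theta L}$. The first part of (a) follows from (\ref{loops}). Part (b) follows from $f\circ\gamma_a=f$ by Taylor expansion.

By Lemma \ref{scale}, each loop with $|\gamma|\le C\rho$ satisfies
\begin{equation}\label{coordinates}
\hat\gamma=\rho\Big(\sum z_a(\gamma)J\xi_a+O(\epsilon')\Big)
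\end{equation}
at the centre of $Q$, for some $z(\gamma)\in\mathbb R^j$. It then holds on all of $Q$, because an almost Killing field is controlled by its jet. The vectors $z(\gamma)$ are $C\epsilon'$-dense, and they are additive up to $O(\epsilon')$.

Put $\nu=\sum\delta_{z(\gamma)}$. Left multiplication shows that, for a test function $h$, a bounded translation changes $\int h\,d\nu$ by $O(\epsilon'\Theta_\rho)$. Integrating $h*h_0$ in two ways, for a fixed bump function $h_0$, gives
\[
\int h\,d\nu=\lambda\int h\,dz+O(\epsilon'\Theta_\rho),\qquad c\Theta_\rho\le\lambda\le C\Theta_\rho.
\]
Taking $h=\chi(\hat G(z,z))$ proves (c) in $C^0$, in view of (\ref{offset}). In the same way, the tensor
\[
\Theta_\rho^{-1}\rho^{-2}\sum\chi(|\hat\gamma|^2/\rho^2)\,\hat\gamma\otimes\hat\gamma
\]
is $O(\epsilon')$-close to a fixed positive multiple of the projection onto the span of the $J\xi_a$. Define $\mathfrak n_j$ to be the span of its top $j$ eigenvectors. All these quantities have bounded derivatives, so interpolation proves (c) and (d).

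Now apply (\ref{coordinates}) to the power of $[\gamma_a,\gamma_b]$ with exponent $\lfloor\rho/(\ell_a\ell_b)\rfloor$. This gives the bracket relation in (a), with a bounded $\mu$ that satisfies the Jacobi identity up to $O(\epsilon')$.

To see that $\mu$ is almost nilpotent, fix a unit vector $z$, and a loop $\gamma$ with $z(\gamma)=z+O(\epsilon')$. Let $\eta_0=\gamma_b$ and $\eta_{m+1}=[\gamma,\eta_m]$. Put $v_m=\hat\eta_m/(\rho^m\ell_b)\in E_x$ and $A=B(\sum z_aJ\xi_a,\cdot)$. Then
\[
v_{m+1}=Av_m+O(\epsilon'|v_m|).
\]
Since there are only finitely many loops, $v_m=0$ for large $m$.

Choose $\lambda$, comparable to a large multiple of $\epsilon'^{1/N}$, so that no eigenvalue of $A$ has modulus in $(\lambda/2,2\lambda)$. On the circle $|\zeta|=\lambda$ the resolvent of $A$ has norm at most $C\lambda^{-N}$. So the finite sum $V(\zeta)=\sum v_m\zeta^{-m}$ satisfies $\|V\|\le C\lambda^{-N}(\lambda+\epsilon'\|V\|)$ in the averaged $L^2$ norm on that circle. Hence $|v_N|\le\lambda^N\|V\|\le C\lambda$, and therefore $|(\ad_\mu z)^N|\le C\epsilon'^{1/N}$.

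By Engel's theorem and the \L ojasiewicz inequality, $\mu$ is within a fixed power of $\epsilon'$ of a nilpotent Lie bracket. We replace $\mu$ by that bracket.
\end{proof}

The bundle $\mathfrak n_j$ carries the inner product of $E$, the semidefinite form pulled back from $TM$, and the bracket obtained by projecting $B$. In the local frame these are $\hat G$, $G$ and $\mu$, up to $O(\epsilon)$. Let $d_j\in[0,1]$ be the determinant of the second form relative to the first. It is small near degenerate orbits.

\begin{lemma}\label{axis}
Near a point of $U_j$, on a lifted ball of a fixed small radius,
\begin{equation}\label{sublevel}
\vol\{d_j\le\eta\}\le C\eta^c\quad\text{for all }\eta>0.
\end{equation}
Moreover there is $R_0=R_0(n,K)$ such that $|\mu|_G\le R_0$ wherever $d_j\ge\epsilon^c$.
\end{lemma}

\begin{proof}
As $L\to\infty$, the fields subconverge to a basis of a nilpotent algebra $\mathfrak n$ of Killing fields. Let $\mathfrak h$ consist of those that vanish at the centre. For $h\in\mathfrak h$, the map $\ad h$ is nilpotent and is skew on jets, so it is zero. Thus $\mathfrak h$ acts faithfully, by commuting rotations, on the normal space of the orbit. Along a geodesic in a generic normal direction, $\det G$ therefore vanishes to order exactly $2\dim\mathfrak h$. By compactness, some derivative of $d_j$ of order at most $2N$ is at least $c$ at the centre. Van der Corput's sublevel estimate gives (\ref{sublevel}).

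Suppose that $|\mu|_G\to\infty$ along a sequence of points. Write $J\xi=(v_\xi,A_\xi)$, and divide $\mu$ and $A$ by $|\mu|_G$. By (\ref{Kostant}), for $G$-bounded $\xi,\eta$,
\[
v_{[\xi,\eta]}=A_\xi v_\eta-A_\eta v_\xi+o(1),\qquad A_{[\xi,\eta]}=[A_\xi,A_\eta]+o(1).
\]
We show that $A_\zeta\to0$ and $v_\zeta\to0$ for every iterated bracket $\zeta=[\xi,\eta]$ of $G$-orthonormal basis vectors. This contradicts the normalization $|\mu|=1$. Since $\mu$ is nilpotent, we may use descending induction on the length of $\zeta$.

By induction, $[A_\zeta,A_\xi]$ and $[A_\zeta,A_\eta]$ tend to zero. Suppose $|A_\zeta|\ge c$. Let $\Pi$ be the spectral projection of $\sqrt{-1}A_\zeta$ onto a cluster of positive eigenvalues that is separated by $c|A_\zeta|$ from zero and from the rest of the spectrum. The off-diagonal blocks of $A_\xi$ and $A_\eta$ relative to $\Pi$ tend to zero. Hence $\tr\Pi[A_\xi,A_\eta]\to0$, whereas $|\tr\Pi A_\zeta|\ge c$. This contradiction shows that $A_\zeta\to0$.

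Next, $A_\xi v_\zeta=v_{[\xi,\zeta]}+A_\zeta v_\xi+o(1)\to0$, and similarly $A_\eta v_\zeta\to0$. So $|v_\zeta|^2=\langle v_\zeta,A_\xi v_\eta-A_\eta v_\xi\rangle+o(1)\to0$.
\end{proof}

\section{The weight of a nilpotent fibre}

\subsection{Facts from invariant theory}

Let $\mu$ be a nilpotent Lie bracket on $\mathbb R^j$, and $G$ an inner product. Let $W$ be a symmetric operator, with eigenvalues $W_a$ in an orthonormal eigenbasis. We call $W$ \emph{compatible} if $\mu_{ab}^c=0$ whenever $W_c<W_a+W_b$. The Ricci operator of the left-invariant metric satisfies
\[
\langle\Ric_\mu,W\rangle=\tfrac14\sum(\mu_{ab}^c)^2(W_c-W_a-W_b).
\]
For compatible $W$ this is nonnegative, and it vanishes only if $W$ is a derivation. We use two known results.

\medskip\noindent
(K1) (Kempf \cite{Ke}; Lauret \cite[Section 2]{La}.) There is a unique compatible operator $W_\mu$ closest to $I$. It is positive definite. Its eigenvalues are independent of $G$ and lie in a finite set of rational numbers. Its flag, formed by the sums of eigenspaces with eigenvalues $\ge\lambda$, is independent of $G$ and is preserved by all derivations.

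\medskip\noindent
Compatibility is preserved by positive scaling. Hence
\[
a(\mu):=\tr W_\mu=|W_\mu|^2,\qquad|W_\mu-I|^2=j-a(\mu).
\]
If $\mu=0$, then $W_\mu=I$. Otherwise $W_\mu=I+\beta/|\beta|^2$, where $\beta$ is Lauret's stratum label, with $\tr\beta=-1$ and $|\beta|^{-2}=j-a(\mu)$. By \cite{Ke}, $\beta$ is also the optimal direction over $\mathbb C$.

\medskip\noindent
(K2) (Ness and Mumford \cite{Ne}; Brion \cite{Br}.) The label $\beta$ lies in the moment polytope of the orbit closure of $\mu$. That is, for some $k$ there is a $GL_j(\mathbb C)$-equivariant polynomial map $F$ of degree $k$, from brackets to the irreducible module of extremal weight $k\beta$, with $F(\mu)\neq0$.

\begin{lemma}\label{ideal}
If $\mathfrak n\ne0$ is nilpotent, then $a(\mathfrak n)\ge1$. If $\mathfrak n$ is a proper ideal in a nilpotent algebra $\mathfrak m$, then $a(\mathfrak m)>a(\mathfrak n)$.
\end{lemma}

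\begin{proof}
A positive operator with $|W|^2=\tr W$ has an eigenvalue at least $1$. For the second claim, $\mathfrak m$ preserves the flag of $W_{\mathfrak n}$. So $W=W_{\mathfrak n}\oplus0$ is compatible with $\mathfrak m$, and $|W-I|^2=\dim\mathfrak m-a(\mathfrak n)$. Since $W$ has a kernel, it is not $W_{\mathfrak m}$.
\end{proof}

\subsection{A bounded convex function}

Gradients and Hessians in $G$ are taken along the geodesics $G(e^{tX}\cdot,e^{tX}\cdot)$, with $X$ symmetric. Put
\[
\mathcal G(W)=\langle W,\Ric_\mu\rangle+\tfrac12(\tr W-|W|^2).
\]

\begin{lemma}\label{Psi}
Given $R$, there are $\sigma>0$ and a continuous function $\Psi(\mu,G)\ge0$ as follows. The function $\Psi$ is invariant under changes of basis, it is convex in $G$, and its $G$-derivatives of all orders are bounded. The operator $W=I+\nabla\Psi$ is continuous. If $\mu$ is nilpotent and $|\mu|_G\le R$, then
\begin{enumerate}
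\item[\rm(a)] $W\ge\sigma I$, $\ |W|^2\ge a(\mu)$ and $\mathcal G(W)\ge0$;
\item[\rm(b)] if $\mathcal G(W)=0$, then $W=W_\mu$, this operator is a derivation, and every $X$ in the kernel of the Hessian $H$ of $\Psi$ commutes with $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_1<\dots<a_q<j$ be the values of $a$ on nonzero nilpotent brackets, and put $b_i=1/(j-a_i)$. Take finitely many of the maps in (K2), and form tensor powers and direct sums. For a suitable integer $P$ this gives equivariant maps $F_i$ of degree $k_i=P/(2b_i)$ with two properties. First, $F_i(\mu)\neq0$ whenever $a(\mu)=a_i$. Second, all weights of the target of $F_i$ have norm at most $k_i\sqrt{b_i}$.

Put $x_i=P^{-1}\log|F_i(\mu)|_G^2$ and $W_i=I+\nabla x_i$. Where $F_i\ne0$, the function $x_i$ is convex with bounded derivatives, and $\tr W_i=a_i$ by homogeneity.

In an eigenbasis of $W_\mu$, each weight $\lambda$ occurring in $F_i(\mu)$ satisfies $\langle\lambda,W_\mu\rangle\ge0$. Equivalently, $\langle\lambda,\beta\rangle\ge k_i|\beta|^2$. This has three consequences, of which the last two follow by Cauchy-Schwarz.
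\begin{itemize}
\item $\langle W_i,W_\mu\rangle\ge a(\mu)$ whenever $F_i(\mu)\neq0$.
\item $F_i(\mu)=0$ if $a_i<a(\mu)$.
\item If $a_i=a(\mu)$, then $F_i(\mu)$ is an extremal vector of weight $k_i\beta$, and $W_i=W_\mu$.
\end{itemize}

From now on $\mu$ is nilpotent with $|\mu|\le R$. Let $\sigma_0$ be the least eigenvalue occurring in (K1), and put
\[
y_i=\sum_{i'<i}|F_{i'}|^2,\qquad e_i=\mathcal G(W_i)_-+(\sigma_0-\lambda_{\min}(W_i))_+.
\]
The function $|F_i|^2e_i$ is continuous and semialgebraic, and it vanishes where $y_i=0$. By the \L ojasiewicz inequality, it is bounded by a constant times a positive power of $y_i$.

We construct $\Psi^{(i)}$ by descending induction, so that $W^{(i)}=I+\nabla\Psi^{(i)}$ satisfies
\begin{equation}\label{induction}
\mathcal G(W^{(i)})\ge-Cy_i^{\alpha_i},\qquad W^{(i)}\ge\sigma_i-Cy_i^{\alpha_i},
\end{equation}
for some $\sigma_i>0$ and $0<\alpha_i\le1$. Start with $\Psi^{(q+1)}=0$. Here $\mathcal G(I)=-\frac14|\mu|^2$, and $y_{q+1}$ vanishes only at $\mu=0$, so (\ref{induction}) holds.

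Given $\Psi^{(i+1)}$, put $\alpha=\alpha_{i+1}$. Choose a smooth convex function $m$ with $m(t)=e^{\alpha Pt}$ for $t\ll0$, with $0<m'<1$ for $t<0$, and with $m'=1$ for $t\ge0$. Put $m(-\infty)=0$ and define
\[
\Psi^{(i)}=\Psi^{(i+1)}+m\big(x_i+A-\Psi^{(i+1)}\big),
\]
where $A$ is large. This function is convex in $G$. With $\pi=m'$ we have $W^{(i)}=\pi W_i+(1-\pi)W^{(i+1)}$, and
\[
\mathcal G(W^{(i)})=\pi\mathcal G(W_i)+(1-\pi)\mathcal G(W^{(i+1)})+\tfrac12\pi(1-\pi)|W_i-W^{(i+1)}|^2.
\]
The traces of $W_i$ and $W^{(i+1)}$ differ by a definite amount, so the last term is at least $2c\pi(1-\pi)$.

Where $\pi<1$ we have $|F_i|^{2\alpha}\le Ce^{-\alpha PA}\pi$. So for large $A$, the error $C(1-\pi)|F_i|^{2\alpha}$ coming from $y_{i+1}=y_i+|F_i|^2$ is at most $c\pi(1-\pi)$, and also at most $\sigma_{i+1}/4$. Moreover $\pi\le C(A)|F_i|^{2\alpha}$, so $\pi e_i$ is bounded by a constant times a power of $y_i$. This proves (\ref{induction}). It also shows that
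\begin{equation}\label{strict}
\mathcal G(W^{(i)})\ge\pi\mathcal G(W_i)+c\pi(1-\pi)\quad\text{where }y_i=0.
\end{equation}

Take $\Psi=\Psi^{(1)}$, for which $y_1=0$. The operator $W$ is a convex combination of $I$ and the $W_i$. So $\langle W,W_\mu\rangle\ge a(\mu)=|W_\mu|^2$, which completes (a).

For (b), the case $\mu=0$ is trivial. Otherwise let $a_i=a(\mu)$. Then $y_i=0$, $W=W^{(i)}$, $W_i=W_\mu$ and $\pi>0$. If $\mathcal G(W)=0$, then (\ref{strict}) forces $\pi=1$ and $\langle W_\mu,\Ric_\mu\rangle=0$. If also $H(X,X)=0$, then the extremal vector $F_i(\mu)$ is an eigenvector of $X$. So $X$ preserves the flag of $W_\mu$, and being symmetric it commutes with $W_\mu$.
\end{proof}

\subsection{The evolution formula}

Suppose that $\xi_1,\dots,\xi_j$ are time-independent Killing fields of (\ref{flow}), with nilpotent structure constants $\mu$ and Gram matrix $G>0$. Put
\[
\varphi=\tfrac12\log\det G+\Psi(\mu,G).
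\]
Regard $W$ as a symmetric tensor supported on the tangent spaces of the orbits. Directions normal to the orbits are called horizontal.

\begin{lemma}\label{evolution}
We have $\partial_s\varphi=-\langle W,\Ric+\frac12g\rangle$ and $\nabla\varphi=-\dv W$. If the $\xi_a$ are orthonormal eigenvectors of $W$ at a point, then at that point
\begin{equation}\label{box}
-\Box\varphi=\tfrac12|W|^2+\mathcal G(W)+\sum_aW_a|(\nabla\xi_a)^{hh}|^2+\tfrac14\sum_{k\ \rm hor}H(\nabla_kG,\nabla_kG).
\end{equation}
\end{lemma}

\begin{proof}
At $G=I$ we have $d\varphi=\frac12\langle W,dG\rangle$, which gives the first formula. Write $W=W^{ab}\xi_a\otimes\xi_b$. This tensor is invariant under the $\xi_a$ and $\mu$ is unimodular, so $\sum_a\xi_a(W^{ab})=0$. Hence $\dv W=W^{ab}\nabla_{\xi_a}\xi_b=-\frac12W^{ab}\nabla G_{ab}=-\nabla\varphi$.

Since $\Delta\xi_a=-\Ric(\xi_a)$, we have $\Box G_{ab}=-G_{ab}-2\langle\nabla\xi_a,\nabla\xi_b\rangle$. The chain rule gives
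\[
\Box\varphi=\sum_aW_a\Big(-\tfrac12-|\nabla\xi_a|^2+\tfrac12\sum_{k,e}(\nabla_kG_{ae})^2\Big)-\tfrac14\sum_kH(\nabla_kG,\nabla_kG).
\]
For horizontal $k$ we have $\langle\nabla_k\xi_a,\xi_e\rangle=\frac12\nabla_kG_{ae}$. So the mixed components of $\nabla\xi_a$ cancel the horizontal part of the inner sum.

For the vertical directions,
\[
2\langle\nabla_{\xi_c}\xi_a,\xi_e\rangle=\mu_{ca}^e+\mu_{ce}^a+\mu_{ae}^c,\qquad\xi_cG_{ae}=\mu_{ca}^e+\mu_{ce}^a.
\]
Put $P_a=\sum_{c,e}(\mu_{ce}^a)^2$ and $Q_a=\sum_{c,e}(\mu_{ca}^e)^2$. Because $\tr(\ad\xi_a)^2=0$, the vertical terms in the bracket add up to $\frac14P_a$.

The function $\varphi$ is constant along $G=e^{tZ^T}e^{tZ}$, where $Z=\ad\xi_c$. Differentiating twice gives $\frac14H(\xi_cG,\xi_cG)=\frac12\langle W,ZZ^T-Z^TZ\rangle$. The sum of this over $c$ is $\frac12\sum W_a(P_a-Q_a)$. The total vertical contribution is therefore $\sum W_a(\frac12Q_a-\frac14P_a)=-\langle W,\Ric_\mu\rangle$, and (\ref{box}) follows.
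\end{proof}

This proof is algebraic in finitely many derivatives of the fields. So for the fields of Lemma \ref{local}, the three formulas hold up to $O(\epsilon\,d_j^{-C})$.

\section{Weighted entropy and Ricci flow}

\subsection{The global weight}

Use Lemma \ref{Psi} with $R=R_0+1$. To make $\Psi$ smooth in $\mu$, replace each $|F_i|^2$ by $|F_i|^2+\iota$, where $\iota=e^{-\delta_0L}$ and $\delta_0\ll\theta_0$. This changes $\Psi$ by $O(\iota^c)$. By interpolation, the same is true of its derivatives in $G$ and $\log\iota$. The derivatives in $\mu$ become $O(\iota^{-C})$.

Fix constants $0<p\le1$ and $\delta_1\ll\min(p,\delta_0)$; we choose $p$ in Proposition \ref{key}. On the part of $U_j$ where $d_j>e^{-4\delta_1L}$, evaluate the smoothed function on the bracket and the form $G$ of $\mathfrak n_j$. We obtain a function $\Psi_j$ and a tensor $W_j$ on $M$. In the local model they agree with $\Psi(\mu,G)$ and $W$ up to $O(e^{-cL})$, together with their derivatives. Put
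\[
\psi_j=\tfrac12\log d_j+\Psi_j.
\]
By Lemma \ref{axis}, $\Psi_j$ is bounded. By Lemma \ref{local}(c), locally $h_j+\psi_j=\varphi+c_jL+\text{const}+O(e^{-cL})$.

We join the different ranks by a smoothed minimum:
\[
\hat\phi=-\frac1p\log\sum_je^{-ph_j},\qquad w_j=e^{-p(h_j-\hat\phi)},\qquad v=\sum_{i\ne j}w_iw_j.
\]
Then $\sum w_j=1$. The derivatives of $\hat\phi$, $\log w_j$ and $\log v$ are bounded independently of $p$. The first and second derivatives of $w_j$ are $O(pv)$, and those of $\log w_j$ are $O(1-w_j)$. Also
\begin{equation}\label{softmin}
\Box\hat\phi=\sum w_j\Box h_j+O(pv).
\end{equation}

Let $\zeta_j$ be a cutoff function of $(h_j-\hat\phi)/L$, equal to $1$ below $\frac1{16}$ and to $0$ above $\frac1{10}$. It is supported in $U_j$. Let $\omega$ be a translate of a fixed convex function, such that $\omega(t)=t$ for $t\ge-\delta_1L$ and $\omega$ is constant for $t\le-\delta_1L-1$. Then $\omega(\psi_j)$ extends smoothly, as a constant, across the set where $d_j$ is very small. Define
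\begin{gather*}
\tilde\psi_j=\zeta_j\,\omega(\psi_j),\qquad\phi_j=h_j+\tilde\psi_j,\qquad T_j=\zeta_j\,\omega'(\psi_j)W_j,\\
\phi=\hat\phi+\sum w_j\tilde\psi_j,\qquad T=\sum w_jT_j,\qquad
\mathcal Q=\sum w_j\big(-\Box\phi_j-\tfrac12|T_j|^2\big)_+.
\end{gather*}
By (\ref{sublevel}), the functions $\tilde\psi_j$ are bounded in every $L^q$, $q<\infty$, on lifted balls, uniformly in $p$, $\delta_1$ and $L$. Let
\[
\mathfrak e=e^{-cL}+\sum_j\mathbf 1_{\{\zeta_j>0,\ d_j\le e^{-\delta_1L}\}}.
\]
By (\ref{average}) and (\ref{sublevel}), $\int\mathfrak e\,u\le Ce^{-cL}$ for every probability density $u$ with bounded $\nabla\log u$.

\begin{lemma}\label{pointwise}
Up to errors $O(\mathfrak e)$,
\begin{gather*}
\sum w_j\Box\phi_j=-\tfrac12\sum w_j|T_j|^2-\mathcal Q,\qquad|T|^2\le\sum w_j|T_j|^2-\tfrac12\sigma^2v,\\
\sum w_j\partial_s\phi_j=-\langle T,\Ric+\tfrac12g\rangle,\qquad\sum w_j\nabla\phi_j=-\dv T,\\
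\sum w_j\partial_L\phi_j=\sum w_jc_j.
\end{gather*}
Moreover $|T(\nabla f)|\le Ce^{-cL}\|\nabla f\|_{C^{1/2}}$ for every function $f$.
\end{lemma}

\begin{proof}
Where $\zeta_j\ne1$ we have $w_j\le e^{-pL/16}$, while the derivatives of $\phi_j$ and $T_j$ are at most $e^{C\delta_1L}$. Such terms are negligible. Where $\zeta_j=1$, convexity of $\omega$ gives
\[
\Box\phi_j\le(1-\omega')\Box h_j+\omega'\Box\varphi+O(e^{-cL}).
\]
For first derivatives the same relation holds with equality. The terms containing $1-\omega'$ are bounded, and they are supported where $d_j\le e^{-\delta_1L}$.

Lemmas \ref{Psi}(a) and \ref{evolution} now give the four identities. In the formula for $\dv T$ we also use Lemma \ref{local}(b), which shows that $W_j$ almost annihilates the gradients of $w_j$ and $\psi_j$. The same lemma gives the last assertion.

For the inequality, note that $\sum w_j|T_j|^2-|T|^2=\frac12\sum w_iw_j|T_i-T_j|^2$. Outside the exceptional sets, $T_j$ has rank $j$, and its nonzero eigenvalues are at least $\sigma-O(e^{-cL})$. So $|T_i-T_j|\ge\sigma-O(e^{-cL})$ for $i\ne j$.
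\end{proof}

\subsection{The entropy}

For a probability density $u=e^{-f}$ put
\[
\mathcal W_\phi(u,s)=\int_M\big(f-\phi-|\nabla f|^2-R\big)u,\qquad D=\Ric+\nabla^2f+\tfrac12g.
\]
For $\phi=0$ this is the expander entropy of \cite{FIN}, up to a sign and a constant. Let $u$ solve the conjugate heat equation of (\ref{flow}). Then $\frac d{ds}\int\phi u=\int(\Box\phi)u$, and the monotonicity formula of \cite{FIN} gives
\begin{equation}\label{derivative}
\frac d{ds}\mathcal W_\phi=-2\int|D|^2u-\int(\Box\phi)\,u.
\end{equation}
Let $\mathcal E(s)=\sup_u\mathcal W_\phi(u,s)$. As in \cite{FIN}, strict concavity gives a unique smooth positive maximizer, and it satisfies
\begin{equation}\label{EL}
2\Delta f-|\nabla f|^2+R+\phi-f+\mathcal E=0.
\end{equation}
The function $\mathcal E$ is locally Lipschitz. Flowing the maximizer backwards shows that, almost everywhere, $\mathcal E'$ is at most the right side of (\ref{derivative}) evaluated at the maximizer.

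\begin{lemma}\label{maximizer}
The maximizer satisfies $|f-\hat\phi-\mathcal E|\le C$. On lifted balls, $\nabla f$ is bounded in $W^{1,q}$ for each $q<\infty$, and hence in $C^{1/2}$. The bounds are independent of $p$ and $L$. In particular,
\begin{equation}\label{size}
\mathcal E=\log\int_Me^{-\hat\phi}+O(1).
\end{equation}
The same statements hold with $\phi=\hat\phi=0$.
\end{lemma}

\begin{proof}
Put $\psi=\phi-\hat\phi$ and solve $k-2\Delta k=\psi$. Work on the lifted ball centred at a maximum point of $|k|$. The solution with zero boundary values is bounded, by the $L^q$ bound for $\psi$. The remaining homogeneous solution is at most $(1-c)\max|k|$ at the centre. So $|k|\le C$, and interior estimates give $|\nabla k|\le C$.

By (\ref{EL}), the function $F=f-\hat\phi-k-\mathcal E$ satisfies
\[
2\Delta F-F=|\nabla(F+\hat\phi+k)|^2-2\Delta\hat\phi-R.
\]
The maximum principle gives $|F|\le C$. Finally $y=e^{-f/2}$ solves the linear equation $4\Delta y=(R+\psi-k-F)y$, and $\log y$ has bounded oscillation on unit balls. Interior $W^{2,q}$ estimates finish the proof.
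\end{proof}

Fix $B_0$ so that $\|\nabla f\|_{C^{1/2}}\le B_0$ holds for these maximizers $u$, and also for the densities $w_ju/\int w_ju$. Define the \emph{dissipation}
\[
\mathcal D=\int_M\Big(2|D-\tfrac12T|^2+\mathcal Q+\tfrac18\sigma^2v\Big)u.
\]

\begin{proposition}\label{key}
If $p$ is small and $L$ is large, then every probability density with $\|\nabla f\|_{C^{1/2}}\le B_0$ satisfies
\begin{align}
-2\int|D|^2u-\int(\Box\phi)\,u&\le-\mathcal D+Ce^{-cL},\label{mono}\\
4\int|D|^2u&\ge\int\sum w_j|T_j|^2u-Ce^{-cL}.\label{static}
\end{align}
\end{proposition}

\begin{proof}
Put $I=-\int(\Box\phi)u$, $\ \bar a=\int\sum w_j|T_j|^2u$ and $\bar v=\int vu$. Let $\mathsf E$ denote any quantity of size at most $C_1p\bar v+Ce^{-cL}$, where $C_1$ is independent of $p$.

Expand $\Box\phi$ using (\ref{softmin}), and integrate the terms $\nabla w_j\cdot\nabla\tilde\psi_j$ by parts. The terms with derivatives of $w_j$ are then bounded by $Cp\int(1+\sum|\tilde\psi_j|)vu$. By (\ref{average}) with $U=vu$, this is $\mathsf E$. So Lemma \ref{pointwise} gives
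\begin{equation}\label{first}
I=\tfrac12\bar a+\int\mathcal Qu+\mathsf E.
\end{equation}
We also have $I=-\int(\partial_s\phi-\nabla f\cdot\nabla\phi)u$, and
\[
\int(\dv T)(\nabla f)\,u=\int\big(T(\nabla f,\nabla f)-\langle T,\nabla^2f\rangle\big)u.
\]
So the same lemma gives
\begin{equation}\label{second}
I=\int\langle T,D\rangle u+\mathsf E.
\end{equation}
Write $I=2I-I$, using (\ref{second}) for the first term and (\ref{first}) for the second. Since $\int|T|^2u\le\bar a-\frac12\sigma^2\bar v+Ce^{-cL}$, we get
\[
-2\int|D|^2u+I\le-2\int|D-\tfrac12T|^2u-\int\mathcal Qu-\tfrac14\sigma^2\bar v+\mathsf E.
\]
Comparing (\ref{first}) with (\ref{second}), and using $\langle T,D\rangle\le|D|^2+\frac14|T|^2$, we get
\[
\tfrac14\bar a\le\int|D|^2u-\tfrac18\sigma^2\bar v+\mathsf E.
\]
Both claims follow once $C_1p\le\sigma^2/8$.
\end{proof}

\section{Proofs of Theorems \ref{comparison} and \ref{gap}}

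\begin{proof}[Proof of Theorem \ref{comparison}]
For fixed $L$, (\ref{mono}) gives $\mathcal E'\le Ce^{-cL}$. By (\ref{count}) and (\ref{size}), $|\mathcal E-\log\mathcal V|\le CL$. Hence, with $S=\log(t_2/t_1)$,
\[
\log\mathcal V(t_2)\le\log\mathcal V(t_1)+CL+CSe^{-cL}.
\]
Take $L$ to be a large multiple of $\log(2+S)$.
\end{proof}

Corollary \ref{diameter} follows, because disjoint balls of radius $\sqrt t$ along a minimizing geodesic each contribute at least $c$ to $\mathcal V(t)$.

\begin{proof}[Proof of Theorem \ref{gap}]
Let $V(s)$ be the volume of the normalized flow, and let $\mathcal E_0$ be the entropy with zero weight. By Lemma \ref{maximizer}, $\mathcal E_0=\log V+O(1)$.

At a point of $U_0$, every loop of size less than $\ell_1$ has size less than $\tau$. A nontrivial such loop would have a power of size between $\tau$ and $4\tau$, which is impossible. So $\Theta_{\rho_0}=1$ there, and (\ref{count}) gives $V\ge e^{-CL}$.

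When $V$ is small, we may therefore take $L=c\log(1/V)$ so that $U_0$ is empty. Then $w_0\le e^{-pL/8}$. For $j\ge1$, Lemmas \ref{ideal} and \ref{Psi} give $|W_j|^2\ge1-O(e^{-cL})$. Applying (\ref{static}) to the maximizer for $\mathcal E_0$, we obtain
\[
\mathcal E_0'\le-2\int|D|^2u\le-\tfrac12+Ce^{c\mathcal E_0}.
\]
If $\varepsilon_0$ is small, then $\mathcal E_0'\le-\frac14$ from time $s_1=\log t_1$ on. So the error term has bounded integral, and $V(s)\le Ce^{-(s-s_1)/2}V(s_1)$. Since $\vol(M,g(t))=t^{n/2}V$, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{model}}

In this section constants may depend on the flow.

\subsection{Blow-down limits}

We recall the structure of collapsed limits \cite{Fu1,Fu2,CFG,Lo10}. Along a subsequence of $(x_k,s_k)$, the lifted flows converge smoothly. The loops converge to a local Lie group of isometries, with a nilpotent Lie algebra $\mathfrak m$. Its dimension is the same at all points of the limit $X$, and at all times within a bounded distance of $s_k$. We have $\dim X=n-\dim\mathfrak m$. Put $j_0=n-\kappa$, which is the least value of $\dim\mathfrak m$. We need three facts.

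\medskip\noindent
(L1) \emph{If $\dim\mathfrak m=j$, then $\Theta_\rho(x_k)\vol B(x_k,1)\ge c\rho^j$ for all $\rho\le\rho_*$ and all large $k$.}

Indeed, $\Theta_\rho$ is comparable to $\rho^N$ divided by the volume of a $\rho$-ball in the frame bundle. By \cite[Section 2]{CFG}, the frame bundle fibres locally over a manifold of dimension $N-j$, by an almost Riemannian submersion whose fibres have bounded second fundamental form. So that ball has volume at most $C\rho^{N-j}\vol B(x_k,1)$.

\medskip\noindent
(L2) \emph{If $(x_k,s_k)\in U_j$ for a fixed large $L$, then $\dim\mathfrak m\le j$.}

Indeed, elements of size $\rho_j$ on the one-parameter subgroups of the limit lie within $\tau$ of $V_j$. So the jets of $\mathfrak m$ make a small angle with a $j$-plane.

\medskip\noindent
(L3) \emph{If $(x_k,s_k)\in U_j$ for parameters $L_k\to\infty$, then the fields $\xi_a$ subconverge to a basis of an ideal $\mathfrak n\subset\mathfrak m$. Suppose that also $(x_k,s_k)\in U_{j'}$ for parameters $L_k'\to\infty$ with $L_k'=o(L_k)$. Then the corresponding ideal $\mathfrak n'$ contains $\mathfrak n$.}

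Indeed, powers of $\gamma_a$ converge to the flow of $\lim\xi_a$. The bundle $\mathfrak n_j$ is defined on $M$, so it is invariant under all loops, and $\mathfrak n$ is an ideal. For the last claim, apply (\ref{coordinates}) at the coarser scale to a suitable power of $\gamma_a$.

\subsection{Further collapse forces dissipation}

From now on $u$ is the maximizer for $\mathcal E$.

\begin{lemma}\label{thin}
Let $s_k,L_k\to\infty$. Suppose that every limit along a subsequence of the times $s_k$ has $\dim\mathfrak m>j$. Then $\int w_ju\le C\mathcal D$ at $(s_k,L_k)$ for large $k$, with $C$ independent of $k$.
\end{lemma}

\begin{proof}
Otherwise $\mathcal D/\int w_ju\to0$ along a subsequence. Put $u'=w_ju/\int w_ju$, and let $D'$ be the associated tensor.

Since $w_j(1-w_j)\le v$, we have $\int(1-w_j)u'\to0$. Both $D'-D$ and $T-T_j$ are $O(1-w_j)$. Hence $\int|D'-\frac12T_j|^2u'\to0$, and so
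\begin{equation}\label{equal}
4\int|D'|^2u'-\int|T_j|^2u'\to0.
\end{equation}
By (\ref{box}) and the definition of $\mathcal Q$, we also have $\mathcal G(W_j)\to0$ in $u'$-measure.

By (L2), we can choose $L_k'\to\infty$ with $L_k'=o(L_k)$ so slowly that, for these parameters, $U_{j'}$ is empty at time $s_k$ for all $j'\le j$. Mark the objects built from $L_k'$ with a prime. Applying (\ref{static}) with the parameter $L_k'$ to the density $u'$, and using (\ref{equal}), we get
\begin{equation}\label{compare}
\int\sum_{j'}w'_{j'}\big(|T'_{j'}|^2-|T_j|^2\big)u'\le o(1).
\end{equation}

The integrand is bounded. By (\ref{sublevel}) and (\ref{average}), up to an arbitrarily small error we may restrict to terms and points where the cutoffs equal $1$, the determinants $d_j$ and $d'_{j'}$ are bounded below, and $\mathcal G(W_j)\to0$.

Along any sequence of such points, (L3) gives limit algebras $\mathfrak n\subset\mathfrak n'$, with $\mathfrak n$ a proper ideal because $j'>j$. By Lemma \ref{Psi}, $|T_j|^2\to a(\mathfrak n)$ and $\liminf|T'_{j'}|^2\ge a(\mathfrak n')$. The function $a$ takes finitely many values, so Lemma \ref{ideal} gives $a(\mathfrak n')-a(\mathfrak n)\ge c(n)>0$. This contradicts (\ref{compare}).
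\end{proof}

The hypothesis of the lemma holds for every sequence when $j<j_0$. So there is $C_2$ such that
\begin{equation}\label{lower}
\sum_{j<j_0}\int w_ju\le C_2\mathcal D\quad\text{whenever $s$ and $L$ are large.}
\end{equation}

\subsection{Finite total dissipation}

Now let the parameter depend on time. Take $L=\delta s$ with $\delta$ small, and put $\mathcal E^*=\mathcal E+c_{j_0}L$. The dependence on $L$ adds the term $-\delta\int(\partial_L\phi)u$ to (\ref{derivative}). By Lemma \ref{pointwise} and (\ref{average}),
\[
\int(\partial_L\phi)u=\sum c_j\int w_ju+O\Big(\int vu+e^{-cL}\Big).
\]
The $c_j$ increase with $j$. So (\ref{mono}) and (\ref{lower}) give, for small $\delta$ and large $s$,
\begin{equation}\label{final}
\frac d{ds}\mathcal E^*\le-\tfrac12\mathcal D-\delta\sum_{j>j_0}\int w_ju+Ce^{-c\delta s}.
\end{equation}

By (\ref{size}) and (\ref{offset}),
\begin{equation}\label{mass}
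e^{\mathcal E^*}\ge c\int_M\rho_{j_0}^{-j_0}\Theta_{\rho_{j_0}}.
\end{equation}
By the definition of $\kappa$, some sequence $(x_k,s_k)$ has a limit with $\dim\mathfrak m=j_0$. Along it, (L1) bounds the right side of (\ref{mass}) from below. Together with (\ref{final}), this shows that $\mathcal E^*$ is bounded for all large $s$. Using (\ref{lower}) once more, we obtain
\begin{equation}\label{finite}
\int^\infty\Big(\mathcal D+\int_M(1-w_{j_0})u\Big)ds<\infty.
\end{equation}

Given any $s_k\to\infty$, choose $s_k'\in[s_k,s_k+1]$ at which the integrand in (\ref{finite}) tends to zero. The conclusion of Lemma \ref{thin} then fails for $j=j_0$. So some limit along the times $s_k'$ has $\dim\mathfrak m=j_0$. With the same base points, the same holds along the times $s_k$. This proves part 1.

\subsection{The limits of dimension $\kappa$}

Let $X$ be a limit along $(x_k,s_k)$ with $\dim\mathfrak m=j_0$. By Lemma \ref{maximizer}, (L1) and the bound on $\mathcal E^*$, we have $u\ge c/\vol B(x_k,1)$ on each space-time neighbourhood of $(x_k,s_k)$ of fixed size. So by (\ref{finite}), on each lifted cylinder,
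\[
1-w_{j_0},\qquad\mathcal Q,\qquad|D-\tfrac12T|^2
\]
tend to zero in $L^1$. Since $w_{j_0}$ is Lipschitz, it tends to $1$ uniformly. In particular these neighbourhoods lie in $U_{j_0}$, and the fields $\xi_a$ converge to a basis of $\mathfrak m$.

\medskip\noindent
\emph{The limit is an orbifold.} After subtracting $c_{j_0}L$ and constants, $\phi_{j_0}$ converges in $L^1$ to the function $\varphi$ of Lemma \ref{evolution}. Its derivative in $L$ then tends to zero in $L^1$. Since $\mathcal Q\to0$, Lemma \ref{pointwise} gives
\begin{equation}\label{rigid}
\Box\varphi=-\tfrac12|W|^2
\end{equation}
in the sense of distributions, also across the set $\{\det G=0\}$. The function
\[
\varphi-\tfrac12\log\det\hat G=\tfrac12\log d+\Psi,\qquad d=\det G/\det\hat G,
\]
is uniformly bounded in $L^q$, and its image under $\Box$ is bounded. By interior estimates it is bounded. So $d\ge c$ at every point of $X$. Thus $\mathfrak m$ acts locally freely, and $X$ is a Riemannian orbifold. It is complete, being a pointed limit of compact spaces.

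\medskip\noindent
\emph{The volume is finite.} The normalized volume measures converge to a measure on $X$ whose density with respect to $\mathcal H^\kappa$ is locally proportional to $\sqrt{\det G}$ \cite{Fu1}. Consider the measures $\rho_{j_0}^{-j_0}\Theta_{\rho_{j_0}}dv$ at the times $s_k$. They have bounded total mass by (\ref{mass}), and by (L1) they give definite mass to $B(x_k,1)$. By Lemma \ref{local}(c), a subsequence converges to $\lambda\sqrt d\,\mathcal H^\kappa$, where $\lambda>0$ is locally constant, hence constant. Since $d\ge c$, we get $\mathcal H^\kappa(X)<\infty$.

\medskip\noindent
\emph{The soliton equation.} For almost every time, a subsequence of the functions $f$ converges weakly in $W^{2,q}$ after subtracting constants. The limit satisfies
\begin{equation}\label{soliton}
\Ric+\nabla^2f+\tfrac12g=\tfrac12W.
\end{equation}
The $W^{2,q}$ bounds are uniform, so (\ref{soliton}) has a solution at every time.

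Comparing (\ref{rigid}) with (\ref{box}), we see that $\mathcal G(W)$, $(\nabla\xi_a)^{hh}$ and $H(\nabla_kG,\nabla_kG)$ for horizontal $k$ all vanish. The vanishing of $(\nabla\xi_a)^{hh}$ means that the horizontal distribution is integrable. Let $\Sigma$ be a horizontal leaf, and let $\mathsf N$ be the simply connected group with Lie algebra $\mathfrak m$. The metric is locally $G(y)+g_\Sigma$ on $\mathsf N\times\Sigma$, with $G(y)$ left invariant.

By Lemma \ref{Psi}(b), $W=W_\mu$ is a derivation that commutes with $G^{-1}dG$ along $\Sigma$. Its flag is fixed, so $W$ is constant along $\Sigma$ as an endomorphism of $\mathfrak m$. The automorphisms $e^{tW}$ of $\mathsf N$ therefore generate a vector field $Z$ with $\mathcal L_Zg=2W$. Now (\ref{soliton}) is the soliton equation with $Y=\nabla f-\frac12Z$. This proves part 2. \qed

\section{Further discussions}

Three questions are left open. First, Theorem \ref{model} does not describe the limits of dimension less than $\kappa$, such as those along cusps. Second, we have not tried to find the best power of $\log t$ in Corollary \ref{diameter}.

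Third, the curvature bound (\ref{III}) is used throughout. Our results therefore do not apply to flows with singular or non-flat Ricci-flat fibres, which include most K\"ahler-Ricci flows on minimal models. To treat them one would need a replacement for (\ref{box}) when the fibres have no symmetry.

On a limit of dimension $\kappa$, the trace of (\ref{soliton}) suggests volume growth at the rate $t^{(n-a(\mathfrak m))/2}$. Together with Theorem \ref{gap}, this leads to the following analogue of abundance.

\begin{conjecture}
For every Type III Ricci flow on a closed $n$-manifold there is a nilpotent Lie algebra $\mathfrak m$ such that $\vol(M,g(t))$ is comparable to $t^{(n-a(\mathfrak m))/2}$. In particular, the exponent of volume growth lies in a finite set of rational numbers depending only on $n$.
\end{conjecture}

\end{document}
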